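\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\def\beginProof{\par{\bf Proof: }}
\def\endProof{{\bf Q.E.D.}\par\medskip}
\def\ar#1{\widehat{#1}}
\def\adeg{\widehat{\rm deg}\,}
\def\ch{{\rm ch}}
\def\BZ{{\bf Z}}\def\BQ{{\bf Q}}\def\BR{{\bf R}}\def\BC{{\bf C}}\def\BP{{\bf P}}
\def\CA{{\cal A}}\def\CH{{\cal H}}\def\CM{{\cal M}}\def\CX{{\cal X}}

\begin{document}
\title{Arithmetic volumes of moduli spaces of flat surfaces and of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We compute the Arakelov counterpart of the Masur--Veech volume for every stratum of
abelian differentials. Up to a rational multiple of $\log2$, we also compute the height
of the projectivized cotangent bundle of $\CM_{g,n}$ for the Teichm\"uller metric, for
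all $g$ and $n$. The ratio of arithmetic to geometric volume is given by the height of a
projective space and a weighted sum of the numbers $\zeta'(1-2k)/\zeta(1-2k)$. The
weights are ratios of Chern numbers.
\end{abstract}

\section{Introduction}

This article carries the arithmetic proportionality principle of K\"ohler \cite{K} over
to moduli spaces which are not locally symmetric. Set
$$
Z_k:=\frac{\zeta'(1-2k)}{\zeta(1-2k)},\qquad \CH_p:=\sum_{j=1}^p\frac1j,\qquad
s_n:=\frac12\sum_{p=1}^n\CH_p\,\,.
$$
Thus $s_n$ is the height of $\BP^n_\BZ$. Consider the projectivized logarithmic
cotangent bundle of $\overline\CM_{g,n}$ over $\BZ$. Its points are lines of quadratic
differentials $\varphi$, and its relative dimension is $2d-1$, where $d=3g-3+n$. The norm
$\frac1\pi\int|\varphi|$, which is dual to the Teichm\"uller metric up to scale, defines
a class $\ar\eta=\ar c_1({\cal O}(1))$. We prove in Theorem \ref{curves} that
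\begin{equation}\label{intro}
\adeg\ar\eta^{\,2d}\equiv2\Big(s_{2d-1}+\sum_{k=1}^dw_kZ_k\Big)\int\eta^{2d-1}
\pmod{\BQ\log2}.
\end{equation}
The integral on the right is the Masur--Veech volume, up to an elementary factor. The
$w_k$ are rational numbers given by the Chern character of the Hodge bundle of the Prym
varieties. They add up to $d$, and $w_1$ is a sum of Lyapunov exponents of the
Teichm\"uller flow. For strata of abelian differentials we obtain a formula of the same
shape which is exact at all primes (Corollary \ref{strata}). Both results follow from
Theorem \ref{main} on an arbitrary line of one-forms on a degenerating family of abelian
varieties.

The case of $\CM_{1,1}$ is the formula of Bost and K\"uhn \cite{Kuehn}. Its known
generalizations mostly concern Shimura varieties, see e.g.\ \cite{BBK}, \cite{JP}. We know
of no earlier evaluation of an arithmetic volume of the moduli of curves of arbitrary
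genus. The description of Masur--Veech volumes by intersection numbers is due to Sauvaget
\cite{Sa}, Chen, M\"oller, Sauvaget and Zagier \cite{CMSZ}, \cite{CMS}, and Costantini,
M\"oller and Zachhuber \cite{CMZ}.

The zeta values come from the formula for the arithmetic Pontrjagin classes of abelian
schemes in \cite{K}, which is unconditional by work of Tang \cite{Tang}. There are two
obstacles to applying it. First, the area metric is not good in the sense of Mumford
\cite{CMZ}, so the intersection theory of Burgos, Kramer and K\"uhn \cite{BKK} does not
define our heights. Section 2 does this by a capacity estimate. Second, K\"ohler's
formula says nothing about the boundary. Its extension was raised as a problem in
\cite{K} and is predicted by the conjectures of Maillot and R\"ossler \cite{MR}. Having no
reference for the numerical form that we need, we prove it in Section 3.

The results fall short of a complete answer in three respects. We do not determine the
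coefficient of $\log2$ in (\ref{intro}). We have no closed expression for all the Chern
numbers $w_k$. And we do not obtain the arithmetic volume of $\CM_g$ for the
Weil--Petersson metric.

\section{Metrics near the boundary}

We use the conventions of \cite{Soule}; in particular $\adeg a(\omega)=\frac12\int\omega$.
Arithmetic Chern numbers are defined on any projective flat $\BZ$-scheme with smooth
generic fibre, and they satisfy the projection formula \cite[\S2]{GS92}. On a stack they
are defined by pulling back to a generically finite cover and dividing by its degree.

A {\bf family} of dimension $m$ consists of a normal integral scheme $Y$, projective and
flat over $\BZ$, and a semi-abelian scheme $G\to Y$ of relative dimension $d$ whose
generic fibre is a principally polarized abelian variety. We require that $S:=Y(\BC)$ be
smooth of dimension $m$, and that $G$ be abelian over the complement $S^\circ$ of a simple
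normal crossing divisor $\sum B_i\subset S$. By \cite{FC}, every principally polarized
abelian variety over the function field of $Y$ extends to a family over some generically
finite cover.

Let $E:=({\rm Lie}\,G)^*$ be the Hodge bundle. Set $y_i:=-\log|\sigma_i|^2$, where
$\sigma_i$ is the canonical section of ${\cal O}(B_i)$ and the smooth norm is scaled so
that $y_i\geq3$. Set $y:=3+\sum y_i$ and $\psi:=-\sum\log y_i$. For a large K\"ahler form
$\omega$ on $S$, the form $\omega_P:=\omega+dd^c\psi$ is a metric of Poincar\'e type on
$S^\circ$. By {\bf Poincar\'e charts} we mean its usual charts of bounded geometry: if
$e^{2\pi iw}=0$ is a local equation of a $B_i$, one uses the coordinate
$(w-w_0)/{\rm Im}\,w_0$ near $w_0$.

Near a point of $S$, choose a Lagrangian sublattice of the nearby period lattices which
lies in the period lattice at that point. It provides coordinates $z_j$ on
${\rm Lie}\,G$ and a period matrix $\tau$. The Hodge metric $h$ on $E|_{S^\circ}$ is
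normalized to have the matrix $4\pi\,{\rm Im}\,\tau$ in the frame $(2\pi i\,dz_j)$. For
Jacobians, $h$ is the flat area divided by $\pi$. Fix finitely many such frames covering
$S$. We consider metrics $\kappa$ on $E|_{S^\circ}$ whose matrices satisfy
\begin{equation}\label{control}
C^{-1}\leq\kappa\leq Cy,\qquad -C_\alpha\kappa\leq\partial^\alpha\kappa\leq C_\alpha\kappa
\end{equation}
for all real partial derivatives $\partial^\alpha$ in Poincar\'e charts. Every smooth
metric $h_0$ on $S$ satisfies (\ref{control}). So does $h$: the first condition is the
standard growth of the period matrix, and the second is Harnack's inequality for the
positive pluriharmonic functions $v^*({\rm Im}\,\tau)v$. Convex combinations preserve
(\ref{control}).

A {\bf regularization} is a collection of smooth metrics $h_T$ on $S$, invariant under
complex conjugation, which satisfy (\ref{control}) uniformly in $T$ and agree with $h$ on
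any given compact subset of $S^\circ$ for large $T$. To construct one, choose a cut-off
function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Choose a
smooth $\rho\geq0$ with $\rho=0$ on $(-\infty,1]$ and $\rho(s)=2s$ for $s\geq2$. Set
\begin{equation}\label{reg}
h_T:=\chi(y/T^3)\,e^{-\rho(\log(y/T))}\,h+(1-\chi(y/T))\,h_0\,\,.
\end{equation}
For $y\leq2T$ the derivatives of the second term are absorbed by $h\geq C^{-1}h_0$. For
$2T\leq y\leq T^3$ each term has derivatives bounded by a multiple of itself. For
$y\geq T^3$ the first term and its derivatives are $O(T^2/y)$ and are absorbed by $h_0$.
Thus (\ref{reg}) is a regularization, for every choice of frames. By the Schwarz lemma,
regularizations pull back under morphisms which respect the open parts $S^\circ$.

Now let $L\subset E$ be a line subbundle, equipped with the induced metrics.

\begin{lemma}\label{tail}
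Let $\kappa$ satisfy (\ref{control}). There is a K\"ahler form
$\Omega_\kappa\geq\omega_P$ on $S^\circ$ with respect to which the curvatures of $E$ and
$L$ and the second fundamental form of $L$ are bounded, and
$$
\lim_{T\to\infty}\int_{y\geq T}y^{1/2}\,\Omega_\kappa^m=0\,\,.
$$
The bounds and the convergence depend only on the constants in (\ref{control}).
\end{lemma}
\beginProof
By (\ref{control}) the curvature of $(E,\kappa)$ is bounded with respect to $\kappa$ and
$\omega_P$. Hence $-c_1(L,\kappa)$ is the sum of an $\omega_P$-bounded form and of the
semi-positive form given by the squared norm of the second fundamental form. For a large
constant $M$, the form $\Omega_\kappa:=M\omega_P-c_1(L,\kappa)$ therefore has the first
property. Write $\Omega_\kappa=\omega_1+dd^c\phi$ with
$$
\omega_1:=M\omega-c_1(L,h_0),\qquad \phi:=M\psi+\log(\kappa|_L/h_0|_L)\,\,.
$$
Then $-C\log y\leq\phi\leq C$, so $\phi$ extends to an $\omega_1$-plurisubharmonic
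function on $S$. On $U_t:=\{t-1<\log y<t+1\}$ it equals the bounded function
$\phi_t:=\max(\phi,-C(t+2))$. As $-y$ is quasi-plurisubharmonic, the
Chern--Levine--Nirenberg inequality \cite[III.3]{Dem} gives
$\int_Sy\,(\omega_1+dd^c\phi_t)^m\leq C't^m$ for $t\geq1$. Thus
$\int_{U_t}\Omega_\kappa^m\leq C't^me^{1-t}$. Summing over the integers $t$ proves the
claim.
\endProof

Let $P$ be a homogeneous polynomial over $\BQ$ in the Chern classes of $E$, of $L$ (if
given) and of some fixed smooth Hermitian bundles on $Y$. For $\kappa_0,\kappa_1$
satisfying (\ref{control}), let $\widetilde P(\kappa_0,\kappa_1)$ be the Bott--Chern form
along the path $\kappa_s=(1-s)\kappa_0+s\kappa_1$. It is the integral over $s$ of an
expression which is linear in $\kappa_s^{-1}\dot\kappa_s$ (taken on $E$ or on $L$) and
polynomial in the curvatures. We have
$$
\|\kappa_s^{-1}\dot\kappa_s\|\leq C\min\Big(y,\frac1{s(1-s)}\Big)
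\leq\frac{C\,y^{1/2}}{\sqrt{s(1-s)}}\,\,.
$$
Lemma \ref{tail} for $\kappa_s$ shows that there is a function $\varepsilon(T)\to0$,
depending only on $P$ and the constants, such that
\begin{equation}\label{small}
\int_{y\geq T}|\widetilde P(\kappa_0,\kappa_1)\wedge\theta|\leq
\varepsilon(T)\sup|\theta|_{\omega_P}
\end{equation}
for all forms $\theta$ of complementary degree.

\begin{prop}\label{limit}
If $P$ has degree $m+1$, then $\adeg\ar P:=\lim_{T\to\infty}\adeg\ar P(h_T)$ exists and
is independent of the regularization. If $P$ has degree $m$, then $\int_{S^\circ}P(h)$
equals the Chern number $\int_SP$.
\end{prop}
\beginProof
If two smooth metrics $\kappa_0,\kappa_1$ agree on $\{y\leq T\}$, then
$\widetilde P(\kappa_0,\kappa_1)$ vanishes there. By (\ref{small}) their arithmetic Chern
numbers differ by at most $\varepsilon(T)$. This proves that the limit exists and agrees
with the one for (\ref{reg}). The second claim follows from Lemma \ref{tail}, applied to
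$h_T$ and to $h$.
\endProof

These numbers inherit the projection formula. Set $\xi:=c_1(L^*)$, let $\ar\xi_0$ be its
arithmetic class for $h_0$, and set $u:=\log(h|_L/h_0|_L)$. By Lemma \ref{tail} the limit
is given by the usual formula for a change of metric,
\begin{equation}\label{energy}
\adeg\ar\xi^{\,m+1}=\adeg\ar\xi_0^{\,m+1}+\frac12\sum_{i=0}^m\int_{S^\circ}
u\;\xi(h)^i\wedge\xi(h_0)^{m-i}\,\,,
\end{equation}
with absolutely convergent integrals. So it depends only on the metrized line bundle $L$.

\section{Semi-abelian schemes and Hecke operators}

\begin{theor}\label{bdry}
For every family of dimension $m$, every $k\geq1$ and every $P$ as above of degree
$m+1-2k$,
$$
\adeg\big(\ar\ch_{2k}(E)\,\ar P\big)=-\frac12\Big(Z_k+\frac12\CH_{2k-1}\Big)
\int_S\ch_{2k-1}(E)\,P\,\,.
$$
\end{theor}

Let $D_k(Y,P)$ denote the left side minus the right side, and set $j:=2k-1$. The proof
will follow three lemmas.

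For $n\in\{3,4\}$ let $q$ be the prime dividing $n$. Let $\CX_n$ be a smooth projective
toroidal compactification over $\BZ[1/q,\zeta_n]$ of the level $n$ cover of the moduli
stack $\CA_d$ \cite{FC}. Set $X_n:=\CX_n(\BC)$ and $\delta:=d(d+1)/2$. Recall that the
invariant forms on Siegel space are the polynomials in the Chern forms of $(E,h)$. They
form the cohomology ring of the Lagrangian Grassmannian. In particular
$\ch_{2k}(E,h)=0$, and $\lambda:=c_1(E)$ satisfies the hard Lefschetz theorem in this
ring.

\begin{lemma}\label{homol}
There is a $\BQ$-linear map $x_n:H_{2j}(X_n,\BQ)\to\BR$ such that
$$
D_k(Y,P)\equiv x_n\big(f_*(P\cap[S])\big)\pmod{\BQ\log q}
$$
whenever the family is induced over $\BZ[1/q]$ by a morphism $f:Y[1/q]\to\CX_n$.
\end{lemma}
\beginProof
Esnault and Viehweg \cite[Th.\ 1.1]{EV} show that the canonical extension of a polarized
variation of Hodge structure of weight one with unipotent monodromy has trivial rational
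Chern classes in the Chow ring. Thus $\ch_{2k}(E)$ vanishes in the rational Chow ring of
the generic fibre of $\CX_n$. For a smooth metric $h_0$ on $X_n$ we can therefore write
$$
\ar\ch_{2k}(E,h_0)=\sum_p[V_p]+a(\gamma_0)
$$
with finitely many $\BQ$-cycles $V_p$ in the fibres of $\CX_n$. Take a regularization on
$X_n$ and set
$$
\gamma_T:=\gamma_0+\widetilde\ch_{2k}(h_0,h_T),\qquad
\gamma:=\gamma_0+\widetilde\ch_{2k}(h_0,h)\,\,.
$$
Then $dd^c\gamma_T=\ch_{2k}(E,h_T)$ and $dd^c\gamma=0$. Modulo $\BQ\log q$,
$$
\adeg\big(\ar\ch_{2k}(E,h_T)\ar P(h_T)\big)\equiv
\sum_p\deg\big(V_p\cdot f_*(P\cap[Y_p])\big)\log p+\frac12\int_S\gamma_T\wedge P(h_T)\,\,.
$$
The class $f_*(P\cap[Y_p])$ is the specialization of $f_*(P\cap[Y_\BQ])$. Since $\CX_n$ is
smooth and proper, the first sum depends only on the homology class $f_*(P\cap[S])$.

As to the integral, we have
$$
\int_S\gamma_T\wedge(P(h_T)-P(h_0))=\int_S\ch_{2k}(E,h_T)\wedge\widetilde P(h_0,h_T)\,\,.
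$$
The form $\ch_{2k}(E,h_T)$ is uniformly $\omega_P$-bounded and vanishes where $h_T=h$. So
this tends to zero by (\ref{small}).

Along the linear path from $h_0$ to $h$ or to $h_T$, the matrix $\dot\kappa_s$ and its
derivatives are bounded by a multiple of $\min(y,1/s)\kappa_s$. Hence $\gamma$ and
$\gamma_T$ are uniformly $O(\log y)$ in Poincar\'e charts, together with each of their
derivatives. It follows that $\int\gamma_T\wedge P(h_0)\to\int\gamma\wedge P(h_0)$, and
that $\gamma$ is a log-log form in the sense of \cite{BKK}.

By the Poincar\'e lemma of \cite{BKK}, the inclusion of the smooth forms into the log-log
forms is a quasi-isomorphism for the Hodge filtration. Thus it is a quasi-isomorphism on
the associated Deligne complexes. As $X_n$ is K\"ahler, we get
$\gamma=\alpha+\partial u+\bar\partial v$ with $\alpha$ smooth and closed and with log-log
forms $u,v$. Such forms pull back to $S$ and satisfy Stokes' theorem. Therefore
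$\int_S\gamma\wedge P(h_0)=\int_Sf^*\alpha\wedge P$, which has the required form.
\endProof

Let ${\cal Z}$ be the space of $j$-dimensional $\BQ$-cycles on $\CA_{d,\BQ}$. For
$V\in{\cal Z}$, let $V_n$ be its inverse image in $X_n^\circ$. Let $\Theta_V$ be the
invariant form with $\int_{\CA_d(\BC)}\Theta_V\wedge\beta=\int_V\beta$ for all invariant
forms $\beta$. Let $T_N$ be the Hecke operator on ${\cal Z}$ which averages over the
quotients $A/H$ by the Lagrangian subgroups $H\cong(\BZ/N^2)^d$ of $A[N^2]$. It belongs to
${\rm diag}(N,N^{-1})\in{\bf Sp}_{2d}(\BQ)$, and $T_MT_N=T_{MN}$ for coprime $M,N$.

Equidistribution of translated subvarieties as currents is familiar, see e.g.\ \cite{TT}.
We need the additional fact that no mass escapes to the boundary.

\begin{lemma}\label{equi}
For $V\in{\cal Z}$ and every smooth $2j$-form $\alpha$ on the compact manifold $X_n$,
$$
\lim_{N\to\infty}\int_{(T_NV)_n}\alpha=\int_{X_n}\Theta_V\wedge\alpha\,\,.
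$$
\end{lemma}
\beginProof
Assume first that $\alpha$ has compact support in $X_n^\circ$. Push it down to
$\CA_d(\BC)$ and view it as a vector valued function on
${\bf Sp}_{2d}(\BZ)\backslash{\bf Sp}_{2d}(\BR)$. The Hecke averages of a continuous
compactly supported function converge pointwise to its mean as the degree tends to
infinity \cite{COU}. They are uniformly bounded, and $V$ has finite volume. So the claim
follows by dominated convergence.

In general we may assume that $V$ is irreducible. Set $r:=\delta-j$. Choose successively
modular forms $f_1,\dots,f_r$ vanishing on $V$ whose common zero set in the minimal
compactification has dimension $j$ and meets the boundary in dimension less than $j$.
After taking powers they have a common weight $w$, and $w\lambda$ is base point free. Their
intersection cycle on $\CA_{d,\BQ}$ is $W=V+V'$ with $V'$ effective.

Let $X'$ be a smooth projective compactification of a finite \'etale cover of
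$\CA_d(\BC)$ over which the universal abelian scheme extends to a semi-abelian scheme. Let
$W'$ be the closure of the inverse image of $W$. By \cite[Cor.\ 12.2]{Fulton},
\begin{equation}\label{excess}
w^r\lambda^r=[W']+e
\end{equation}
with an effective cycle $e$. It is supported over the part of the zero set which lies in
the boundary, so $\lambda^j\cdot e=0$. The bundle $E$ is nef on $X'$. Hence each of its
Chern monomials of degree $j$ takes a value between $0$ and $\lambda^j\cdot e$ on $e$
\cite[Cor.\ 2.6]{DPS}. By Proposition \ref{limit} we conclude that $\Theta_W=w^r\lambda^r$.

Now let $X'$ compactify the cover which parametrizes $A$, $H$ and a level $n$ structure on
$A/H$, in such a way that $A/H$ defines a morphism $X'\to X_n$. The Hodge bundles of $A$
and $A/H$ are isomorphic on $X'$. Multiply (\ref{excess}) by the $j$-th power of the
pull-back of a K\"ahler form $\omega$ on $X_n$. This gives
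\begin{equation}\label{mass}
\int_{(T_NW)_n}\omega^j\leq\int_{X_n}w^r\lambda^r\omega^j=\int_{X_n}\Theta_W\wedge\omega^j\,\,.
\end{equation}
By the first part, the positive measures $\omega^j\wedge[(T_NV)_n]$ and
$\omega^j\wedge[(T_NV')_n]$ converge vaguely on $X_n^\circ$. Total mass can only drop in
a vague limit, and (\ref{mass}) shows that it does not drop for their sum. Hence both
sequences are tight on $X_n^\circ$. Since $|\alpha|\leq C\omega^j$ on every subvariety of
dimension $j$, the lemma follows.
\endProof

The next lemma is K\"ohler's computation \cite[\S3]{K} for $q=2$. We need it for $q=3$ as
well, to control the prime $2$.

\begin{lemma}\label{fixed}
Let $q\in\{2,3\}$. There is a real number $t$, depending only on $d$ and $q$, such that
$$
D_k(Y,1)\equiv t\int_S\ch_{2k-1}(E)\pmod{\BQ\log q}
$$
for all $k$ and all families of dimension $2k-1$ for which $G$ is an abelian scheme.
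\end{lemma}
\beginProof
By de Jong's theorem on alterations we may assume that $Y$ is regular and that the
$q$-torsion is rational. We work over $\BZ[1/q,\zeta_q]$. The group $\mu_q$ acts on
$G':=G\otimes\BZ[\zeta_q]$ with $q^{2d}$ isolated fixed points in each fibre. It preserves
the polarization given by the trace form. The Hodge bundle $E'$ of $G'$ is the sum of one
copy of $E$ for each nontrivial character. The equivariant torsion form of ${\cal O}$
vanishes \cite[\S2]{K}. Thus the relative fixed point formula \cite{Tang} reduces, as in
\cite[\S3]{K}, to
$$
1+a(R_{\mu_q}(E'^*))=q^{2d}\,\ar{\rm Td}_{\mu_q}(E')\,\ar{\rm Td}_{\mu_q}(E'^*)\,\,,
$$
where $R_{\mu_q}$ is Bismut's equivariant $R$-class.

Suppose first that all copies of $E$ carry the metric $h$. The right side is the
multiplicative class of $E$ for the series $\big(q\sinh\frac x2/\sinh\frac{qx}2\big)^2$.
Its logarithm is
$$
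2\sum_{k\geq1}(q^{2k}-1)\,\zeta(1-2k)\,\ar\ch_{2k}(E)\,\,.
$$
The Lerch functions $\sum_l\zeta^ll^{-s}$ which define the $R$-class add up to
$(q^{1-s}-1)\zeta(s)$ over the nontrivial $q$-th roots of unity. So the logarithm of the
left side is
$$
-2\sum_{k\geq1}(q^{2k}-1)\,\zeta(1-2k)
\Big(Z_k+\frac12\CH_{2k-1}-\frac{\log q}{1-q^{-2k}}\Big)a(\ch_{2k-1}(E))\,\,.
$$
Comparing and taking degrees gives the claim with $t=0$.

The metrics which actually occur, on the tangent bundle and on the cohomology, are
constant multiples of those induced by $h$. Scaling a metric by $c$ changes $\ar\ch_{2k}$
by $-\log c\cdot a(\ch_{2k-1})$. So their normalization only contributes a constant $t$
which is independent of $k$.
\endProof

{\bf Proof of Theorem \ref{bdry}: }
For an irreducible $V\in{\cal Z}$, choose a family $Y$ which is generically finite over
$V$, and let $D_k(V)$ be $D_k(Y,1)$ divided by the degree. This defines a linear map
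$D_k:{\cal Z}\to\BR$. We first show that it vanishes. Multiplying $G$ by a constant
elliptic curve does not change $D_k$, so we may assume that $d\geq2j+2$.

{\it Step 1: $D_k$ is a Chern number.} We have $\BQ\log2\cap\BQ\log3=0$. By Lemma
\ref{homol}, $D_k(V)$ therefore vanishes when the closures of $V_3$ and $V_4$ are both
homologous to zero. Hence
$$
D_k(V)=\int_{V_3}\alpha_3+\int_{V_4}\alpha_4
$$
with smooth closed forms $\alpha_n$ on $X_n$. By Lemma \ref{equi} there is a real
polynomial $\beta$ in the Chern classes of $E$ such that
$\lim_ND_k(T_NV)=\int_V\beta$ for all $V$.

The isogeny $A\to A/H$ extends to the semi-abelian schemes \cite[I.2.7]{FC}. After
division by $N$, it induces an isometric isomorphism of the Hodge bundles over $\BZ[1/N]$.
Thus $D_k((T_N-1)V)\in\BQ\log\ell$ if $N$ is a power of a prime $\ell$. For $M=2^i$ and
$N=3^i$, the number $D_k((T_M-1)(T_N-1)V)$ consequently lies in
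$\BQ\log2\cap\BQ\log3$. So
$$
D_k(V)=D_k(T_MV)+D_k(T_NV)-D_k(T_{MN}V)\,\,.
$$
Letting $i\to\infty$ we find $D_k(V)=\int_V\beta$.

{\it Step 2: abelian schemes detect all Chern numbers.} Let $\beta'$ be a Chern monomial
of degree $j$, represented by a cycle on the generic fibre of $\CX_3$. The boundary of the
minimal compactification of $\CA_d$ over $\BZ$ has dimension $\delta-d+1<\delta-2j$. By
prime avoidance there are $\delta-2j$ modular forms over $\BZ$ which have no common zero on
this boundary and which cut the given cycle properly. The intersection is a $j$-cycle whose
class is a positive multiple of $\beta'\lambda^{\delta-2j}$. Over any family which covers
one of its components, $G$ is abelian. By the hard Lefschetz theorem, these cycles span the
dual of the space of rational invariant forms of type $(j,j)$.

Lemma \ref{fixed} now shows that $\beta-t\,\ch_j(E)$ is $\log q$ times a rational
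invariant form. Thus
\begin{equation}\label{cong}
D_k(V)\equiv t\int_V\ch_{2k-1}(E)\pmod{\BQ\log q}\qquad\mbox{for all }V\in{\cal Z}\,\,.
\end{equation}

{\it Step 3: the constant.} The congruence (\ref{cong}) also holds for $k=1$, with the
same $d$ and $t$. Apply it to the universal elliptic curve times a constant factor. For
the metric $\|2\pi i\,dz\|^2=4\pi\,{\rm Im}\,\tau$, the formula of Bost and K\"uhn
\cite{Kuehn} reads $\adeg\ar\lambda^2=-(Z_1+\frac12)\deg\lambda$. This says that $D_1$
vanishes on this curve. Hence $t\in\BQ\log q$. So $D_k$ takes values in $\BQ\log q$ for
both $q=2$ and $q=3$, and it vanishes.

{\it Step 4: general $P$.} We return to arbitrary $d$. After passing to a cover, Lemma
\ref{homol} applies for $n=3$ and for $n=4$. By the moving lemma, $f_*(P\cap[Y_\BQ])$ is
rationally equivalent to a cycle whose components all meet the interior. On these
components $x_n$ has values in $\BQ\log q$, by Lemma \ref{homol} and the case $P=1$. Thus
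$D_k(Y,P)\in\BQ\log2\cap\BQ\log3=0$.
\endProof

\section{A proportionality principle for flat surfaces}

\begin{theor}\label{main}
Consider a family of dimension $m\geq2d-1$ and a line subbundle $L\subset E$ with the
Hodge metric. Set $\ar\xi:=\ar c_1(L^*)$. Let $\ar M$ be a product of $m+1-2d$ first Chern
classes of smooth Hermitian line bundles on $Y$. Then
$$
\adeg\big(\ar\xi^{\,2d}\ar M\big)=\int_S\Big(s_{2d-1}\,\xi^{2d-1}
-\sum_{k=1}^dZ_k\,(2k-1)!\,\ch_{2k-1}(E)\,\xi^{2d-2k}\Big)M\,\,.
$$
\end{theor}
\beginProof
For any smooth metric $\kappa$, the bundle $E\otimes L^*$ contains the trivial Hermitian
line bundle. Hence $\ar c_d(E\otimes L^*)=a(b(\kappa))$. By the formula of Bott and Chern
\cite{BC}, the form $b(\kappa)$ can be taken to be a universal polynomial in the curvature
of $E$ and in the second fundamental form of $L$ and its adjoint. Set
$B(\kappa):=b(\kappa)\wedge c_d(E^*\otimes L^*,\kappa)$. Expanding
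$\ar c_{2d}((E\oplus E^*)\otimes L^*)$ by Newton's formulae gives
\begin{equation}\label{newton}
\ar\xi^{\,2d}-2\sum_{k=1}^d(2k-1)!\,\ar\ch_{2k}(E)\,\ar\xi^{\,2d-2k}+\ar Q=a(B(\kappa))\,\,,
\end{equation}
where each term of $Q$ has at least two factors $\ch_{2l}(E)$ with $l\geq1$.

Take $\kappa=h_T$, multiply by $\ar M$ and let $T\to\infty$. By Lemma \ref{tail} the
degree of the right side tends to $\frac12\int_{S^\circ}B(h)\wedge M$. By Theorem
\ref{bdry} the term $\ar Q$ contributes nothing, because $\ch_{2l}(E)$ vanishes in
cohomology. The same theorem evaluates the sum. It remains to show that
\begin{equation}\label{dual}
\int_{S^\circ}\Big(B(h)-2s_{2d-1}\xi^{2d-1}
-\sum_{k=1}^d\CH_{2k-1}(2k-1)!\,\ch_{2k-1}(E)\,\xi^{2d-2k}\Big)\wedge M=0\,\,,
\end{equation}
with all Chern forms of $E$ and $L$ taken for $h$. Let $\Delta$ be the form in brackets.
It is the pull-back of an invariant form on the bundle of lines in $E$ over Siegel space.
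This bundle is ${\bf Sp}_{2d}(\BR)/U$ with $U={\bf U}(1)\times{\bf U}(d-1)$.

Let $F$ be the flag scheme over $\BZ$ of pairs $L\subset E\subset{\cal O}^{2d}$ with $E$
Lagrangian, with the standard metrics. Then $F(\BC)={\bf Sp}(d)/U$ is the compact dual. On
$F$ we have
$$
\ar\xi^{\,2d}=2s_{2d-1}\,a(\xi^{2d-1}),\qquad
\ar\ch_{2k}(E)=-\frac12\CH_{2k-1}\,a(\ch_{2k-1}(E))\,\,.
$$
The first relation is pulled back from $\BP^{2d-1}$ \cite[5.4]{GS90}, and the second from
the Lagrangian Grassmannian \cite[Th.\ 1]{Tam}. So (\ref{newton}) on $F$ shows that the
form $\Delta_F$ defined by the same expression satisfies $a(\Delta_F)=0$. Hence $\Delta_F$
is $dd^c$-closed and pairs to zero with all algebraic classes, and these span the
cohomology. Thus $\Delta_F=\partial u+\bar\partial v$. By averaging we may take $u$ and $v$
to be invariant.

On both homogeneous spaces, the invariant forms make up the same double complex
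$(\Lambda^\bullet(\mathfrak{sp}_{2d}(\BC)/\mathfrak u_\BC)^*)^U$. On both, the Chern
connection of $E$ is given by the projection $\mathfrak{sp}_{2d}(\BC)\to\mathfrak{gl}_d(\BC)$,
and the orthogonal complement of $L$ is the $U$-stable one. So $\Delta_F$ corresponds to
$\Delta$. Therefore $\Delta=\partial u+\bar\partial v$ with invariant forms on
${\bf Sp}_{2d}(\BR)/U$.

Every invariant form pulls back to an $\Omega_h$-bounded form on $S^\circ$. Indeed
$\omega_P$ bounds the Siegel metric, and $\Omega_h$ bounds the second fundamental form.
The cut-off functions $\chi(y/T)$ have uniformly bounded differentials, supported in
$\{y\geq T\}$. By Lemma \ref{tail}, Stokes' theorem thus applies to $(u+v)\wedge M$. This
proves (\ref{dual}).
\endProof

If $v:=\int_S\xi^{2d-1}M$ does not vanish, define rational {\bf weights}
\begin{equation}\label{weights}
w_k:=-\frac{(2k-1)!}{v}\int_S\ch_{2k-1}(E)\,\xi^{2d-2k}M\qquad(1\leq k\leq d)\,\,.
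\end{equation}
They satisfy
\begin{equation}\label{sum}
w_1+\dots+w_d=d\,\,.
\end{equation}
To see this, write the left side of (\ref{newton}) in terms of Chern roots $x_i$ of $E$,
with $\xi=-x_1$. It then vanishes identically. Apply $\sum\partial/\partial x_i$ and use
that the $\ch_{2l}(E)$ vanish in cohomology.

Let $\mu=(m_1,\dots,m_n)$ be a partition of $2g-2$. Let $\BP H(\mu)$ be the closure over
$\BZ$ of the stratum of abelian differentials of type $\mu$ in the projectivized Hodge
bundle over $\overline\CM_{g,n}$. Equip ${\cal O}(-1)$ with the metric
${\rm area}/\pi$, and the cotangent lines at the marked points with arbitrary smooth
metrics. Write $\xi=c_1({\cal O}(1))$, and $\psi_i$ for the classes of the cotangent lines.
By \cite[Th.\ 1.1]{CMSZ}, the number
$v(\mu):=\int\xi^{2g-1}\psi_2\cdots\psi_n$ equals the Masur--Veech volume of the stratum
up to an explicit nonzero factor.

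\begin{cor}\label{strata}
On $\BP H(\mu)$ we have
$$
\adeg\big(\ar\xi^{\,2g}\,\ar\psi_2\cdots\ar\psi_n\big)
=v(\mu)\Big(s_{2g-1}+\sum_{k=1}^gw_k\frac{\zeta'(1-2k)}{\zeta(1-2k)}\Big)
$$
with the weights (\ref{weights}) for $d=g$ and $M=\psi_2\cdots\psi_n$.
\end{cor}
\beginProof
Apply Theorem \ref{main} to the generalized Jacobian over a cover of each component. Its
Hodge bundle is the bundle of stable differentials, and $L={\cal O}(-1)$.
\endProof

Now let $d:=3g-3+n\geq1$. Let $\pi$ be the universal curve over $\overline\CM_{g,n}$, and
let $\BP Q_{g,n}$ be the stack over $\BZ$ of lines in $\pi_*(\omega^{\otimes2}(\sum p_i))$.
Equip ${\cal O}(-1)$ with the norm $\|\varphi\|=\frac1\pi\int|\varphi|$. Set
$\ar\eta:=\ar c_1({\cal O}(1))$, and define its height by the formula (\ref{energy}). The
degree $\int\eta^{2d-1}$ is a nonzero multiple of the Masur--Veech volume of the principal
stratum \cite{CMS}. Let $E^-$ be the bundle of anti-invariant stable differentials on the
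double cover defined by $\sqrt\varphi$. It lives on a generically finite cover of
$\BP Q_{g,n}(\BC)$.

\begin{theor}\label{curves}
The integrals defining the height of $\BP Q_{g,n}$ converge absolutely, and
$$
\adeg\ar\eta^{\,2d}\equiv2\Big(s_{2d-1}+\sum_{k=1}^dw_k\frac{\zeta'(1-2k)}{\zeta(1-2k)}\Big)
\int\eta^{2d-1}\pmod{\BQ\log2},
$$
where the $w_k$ are the weights (\ref{weights}) for $E=E^-$, $\xi=\eta/2$ and $M=1$.
\end{theor}
\beginProof
For $(g,n)=(1,1)$ this is Theorem \ref{main} for $d=1$. In all other cases the generic
differential $\varphi$ has $n$ simple poles and $4g-4+n$ simple zeros. So the Prym variety
of its double cover has dimension $d$. The degree of its polarization is a power of $2$.
Over a finite extension of the function field, divide it by a maximal isotropic subgroup
of the kernel of the polarization. The quotient is principally polarized.

Extend this quotient to a family $Y$ which is generically finite over $\BP Q_{g,n}$. After
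blowing up, the line spanned by $\sqrt\varphi$ extends to a subbundle $L\subset E$. Over
$\BZ[1/2]$, the Hermitian bundle $E$ is the anti-invariant part of the Hodge bundle of the
double cover. Squaring identifies $L^{\otimes2}$ with ${\cal O}(-1)$ at the generic point,
and $\|\sqrt\varphi\|^2=2\|\varphi\|$. We claim that this identification extends to an
isomorphism over $Y[1/2]$.

As $Y$ is normal, it suffices to check this over a discrete valuation ring in which $2$ is
invertible, and we may extend this ring. Let $C$ be the stable pointed curve over it, and
let $\varphi$ generate ${\cal O}(-1)$. Then $\varphi$ does not vanish on some component of
the special fibre. Let $C'\to C$ be the stable model in which the zeros of $\varphi$ are
marked as well. The double cover extends to an admissible cover $\widetilde C\to C'$. It is
tame, so the logarithmic dualizing sheaf of $C'$ pulls back to that of $\widetilde C$.

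On $C'$, the differential $\varphi$ is a regular section of the square of the logarithmic
dualizing sheaf, and it does not vanish on some vertical component. Hence $\sqrt\varphi$
has no pole along any vertical component of $\widetilde C$, and it does not vanish along
all of them. It is holomorphic on the generic fibre. So it is a primitive element of
$H^0(\widetilde C,\omega_{\widetilde C})$, which means that it generates $L$.

This proves the claim. The convergence now follows from (\ref{energy}), and
$\adeg\ar\eta^{\,2d}\equiv2^{2d}\,\adeg\ar\xi^{\,2d}$ modulo $\BQ\log2$. Theorem
\ref{main} gives the result.
\endProof

The first weight has a dynamical meaning.

\begin{prop}\label{lyap}
For a component of $\BP H(2g-2)$, the weight $w_1$ is the sum of the nonnegative Lyapunov
exponents of the Kontsevich--Zorich cocycle. For $\BP Q_{g,n}$ it is the corresponding sum
for the anti-invariant part of the cohomology of the double cover.
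\end{prop}
\beginProof
Let $\nu$ be the pull-back of the invariant volume form under the twistor fibration
$\BP^{2d-1}(\BC)\to\BP^{d-1}({\bf H})$. After scaling, $\nu-\xi^{2d-2}$ is the
differential of an ${\bf Sp}(d)$-invariant form. Pull this relation back to $F(\BC)$,
transfer it to $S^\circ$ and apply Stokes' theorem as in the proof of Theorem \ref{main}.
We get $w_1=-\int\lambda\wedge\nu\big/\int\xi\wedge\nu$.

In both cases, the periods identify the open stratum locally with an open subset of
$\BP^{2d-1}$. The form $\nu$ is a transverse volume form for the foliation by the
Teichm\"uller discs in $\BP(L\oplus\overline L)$, and $\xi\wedge\nu$ is a constant multiple
of the Masur--Veech measure. So $w_1$ is the mean of the ratio $c_1(E,h)/c_1(L,h)$ along
Teichm\"uller discs. By the Kontsevich--Forni formula (see \cite{EKZ}), this mean is the
sum of the nonnegative exponents.
\endProof

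{\bf Example: }On $\BP H(2)$ we have $\int\xi^3=1/640$ by \cite{Sa}. This stratum has
degree $6$ over $\overline\CM_2$, where $3!\,\ch_3(E)=-\lambda_1\lambda_2$ has degree
$-1/5760$. Hence $w_2=2/3$, and (\ref{sum}) gives $w_1=4/3$. This agrees with the known
exponents $1$ and $1/3$. With $s_3=13/6$ we find
$$
\adeg\ar\xi^{\,4}=\frac1{640}\Big(\frac{13}6+\frac43Z_1+\frac23Z_2\Big)
=\frac{13}{3840}-\frac{\zeta'(-1)}{40}+\frac{\zeta'(-3)}8\,\,.
$$

The odd component of $\BP H(4)$ parametrizes plane quartics with a hyperflex. Its
Masur--Veech volume $\pi^6/2430$ \cite{EMZ} corresponds to $\int\xi^5=-1/2592$ by
\cite{Sa}, \cite{CMZ}. It maps birationally onto a divisor whose class in $\CM_3$ is
$308\lambda_1$ \cite{Cu}. The class $5!\,\ch_5(E)=\lambda_2\lambda_3$ vanishes on the
boundary of $\overline\CM_3$, and $\int\lambda_1\lambda_2\lambda_3=1/1451520$. Thus
$w_3=11/20$. Proposition \ref{lyap} and \cite{CM} give $w_1=8/5$, so $w_2=17/20$.
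Therefore
$$
\adeg\ar\xi^{\,6}=-\frac1{2592}\Big(\frac{87}{20}+\frac85\,\frac{\zeta'(-1)}{\zeta(-1)}
+\frac{17}{20}\,\frac{\zeta'(-3)}{\zeta(-3)}
+\frac{11}{20}\,\frac{\zeta'(-5)}{\zeta(-5)}\Big)\,\,.
$$

\end{document}
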